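# Complete stable minimal surfaces in $\mathbb R^4$ are complex curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complete, connected, stable minimal surface immersed in $\mathbb R^4$ is holomorphic for a constant orthogonal complex structure. Nothing is assumed about conformal type, area growth, topology, properness or orientability. This settles the stable Bernstein problem for surfaces in $\mathbb R^4$, whose oriented parabolic case was proved by Micallef in 1984. We also show that every entire area-minimizing integral 2-current in $\mathbb R^4$ is a sum of complex curves, with no growth assumption. In $\mathbb R^8$ the main theorem fails even for simply connected surfaces.

## 1. Introduction

When must a minimal submanifold of a Kähler–Einstein manifold be complex? Following Wolfson [W], Salavessa and Valli [SV] gave conditions under which a compact minimal submanifold of middle dimension is complex or Lagrangian or, in the Ricci-flat case, has constant Kähler angle. For a minimal surface in $\mathbb C^2$, constant Kähler angle means that the surface is holomorphic for one of the hyperkähler complex structures. The natural necessary condition for holomorphicity is stability, since complex curves minimize area. We prove that for complete surfaces in $\mathbb R^4$ it is also sufficient.

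A minimal immersion is *stable* if the second variation of area is nonnegative for all compactly supported variations. We call $X:\Sigma\to\mathbb R^4$ *holomorphic* if it is holomorphic for some orientation of $\Sigma$ and some constant orthogonal complex structure on $\mathbb R^4$.

### Previous results

Complete stable minimal surfaces in $\mathbb R^3$ are planes. This is due to Fischer-Colbrie–Schoen [FCS], do Carmo–Peng [dCP] and Pogorelov [P] in the orientable case, and to Ros [R] in the nonorientable case.

Micallef [M1] proved that a complete, oriented, **parabolic** stable minimal surface in $\mathbb R^4$ is holomorphic. This covers quadratic area growth and finite total curvature. Without parabolicity, the conclusion was known under additional hypotheses on the Gauss map [M1, Sh].

The recent holomorphicity theorems of Fraser–Schoen [FS], Cheng–Karigiannis–Madnick [CKM], Sagman–Thalmaier [ST], Colding–Minicozzi [CM] and Li–Wang [LW] all have hypotheses that include or imply parabolicity. In particular, Li and Wang prove holomorphicity in every $\mathbb R^N$ for complete oriented parabolic surfaces whose finite covers are all stable. Edelen, Franco Reyna and Minter [EFM] proved that area-minimizing 2-currents in $\mathbb R^4$ with quadratic area growth are sums of algebraic curves. They asked whether the components must share one complex structure.

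### New results

**Theorem A.** *Let $X:\Sigma\to\mathbb R^4$ be a complete stable minimal immersion of a connected surface without boundary. Then $\Sigma$ is orientable and $X$ is holomorphic.*

Thus for complete connected immersed minimal surfaces in $\mathbb R^4$, being stable, area-minimizing and holomorphic are equivalent. Theorem A contains the results in $\mathbb R^3$ quoted above. It is false for branched immersions [M2].

For oriented surfaces there is a version that assumes control only on one small disc.

**Theorem B.** *Let $X^k:\Sigma^k\to\mathbb R^4$ be stable minimal immersions of connected oriented surfaces without boundary, each containing a copy of the closed disc $\Delta$. Suppose that $X^k|_\Delta$ converges smoothly to an immersion $X$. Suppose also that the closed intrinsic ball of radius $R_k$ about the centre of $\Delta$ in $\Sigma^k$ is compact, where $R_k\to\infty$. Then $X$ is holomorphic.*

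This lets us treat area-minimizing currents, which may have infinitely many branch points.

**Theorem C.** *Let $T$ be an area-minimizing locally integral 2-current in $\mathbb R^4$ with $\partial T=0$.*

1. *$T$ is a locally finite sum $\sum\theta_i[C_i]$ with positive integers $\theta_i$. Each $C_i$ is a closed irreducible complex curve, with its complex orientation, for an orthogonal complex structure $J_i$.*
2. *If at most one $C_i$ has nonparabolic normalization, the $J_i$ can all be taken equal.*

Part 2 applies under quadratic area growth, so it answers the question in [EFM]. We do not know whether its hypothesis can be dropped.

Stable nonholomorphic surfaces of higher genus exist in high codimension [AM, AMP]. Our last result shows that topology is not the only obstruction, and that parabolicity cannot be removed from the theorem of Li and Wang.

**Theorem D.** *There is a complete, simply connected, stable minimal surface immersed in $\mathbb R^8$ that is not holomorphic for any orthogonal complex structure on any affine subspace containing it.*

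### Method

Identify $\mathbb R^4$ with the quaternions $\mathbb H$. Micallef tests stability on cut-off translations and sums over a basis. We test it on the fields $\lambda\varepsilon$ and $\lambda\varepsilon(X-a)$, where $\lambda:\Sigma\to\mathbb H$ is an arbitrary test function, $\varepsilon\in\{1,i,j,k\}$ and $a\in\mathbb H$. Summing over $\varepsilon$ gives the energy of a Dirac operator, with weight $1$ or $|X-a|^2$.

On a stable nonholomorphic surface this yields a priori estimates. By duality, as in Hörmander's $L^2$ method [H], a fixed inhomogeneous Dirac equation then has a solution for each weight. That solution vanishes where the weight does. Completeness forces all these solutions to coincide, and moving $a$ gives a contradiction.

The quaternionic description of surfaces is standard [BFLPP]. Stryker [St] has given a spinor proof of the theorem in $\mathbb R^3$. Sections 2–4, which prove Theorems A and B, use only the second variation formula and basic elliptic theory.

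## 2. Quaternionic preliminaries

Put $\langle a,b\rangle=\operatorname{Re}(a\bar b)$. Then $\langle ca,b\rangle=\langle a,\bar cb\rangle$ and $\langle ac,b\rangle=\langle a,b\bar c\rangle$. The letter $\varepsilon$ always runs over $1,i,j,k$. We have

$$\sum_\varepsilon\langle a\varepsilon c,u\rangle\langle b\varepsilon c,v\rangle=|c|^2\langle\bar ua,\bar vb\rangle,\qquad \sum_\varepsilon\langle a\varepsilon c,b\varepsilon d\rangle=4\langle a,b\rangle\langle c,d\rangle. \tag{1}$$

The first identity is Parseval's formula, since $\langle a\varepsilon c,u\rangle=\langle\varepsilon,\bar au\bar c\rangle$. The second follows from $\sum_\varepsilon\varepsilon x\bar\varepsilon=4\operatorname{Re}x$.

Let $X:\Sigma\to\mathbb H$ be a minimal immersion of a connected surface. Let $e_1,e_2$ be a local orthonormal tangent frame, also regarded as a pair of quaternions. For a function $\lambda$ write $\lambda_i=d\lambda(e_i)$, and for a 1-form $F$ write $F_i=F(e_i)$. Integrals are taken against area. By minimality, $\operatorname{div}V=\sum_i\langle V_i,e_i\rangle$ has integral zero for every compactly supported $V:\Sigma\to\mathbb H$.

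Let $\perp$ denote normal projection. Letting $u=v$ run over an orthonormal normal basis in (1) gives

$$\sum_\varepsilon\langle(a\varepsilon c)^\perp,(b\varepsilon c)^\perp\rangle=2|c|^2\langle a,b\rangle. \tag{2}$$

### The two Gauss maps

Set
$$n=e_2\bar e_1,\qquad m=\bar e_1e_2 .$$
These are unit imaginary quaternions. They depend only on the local orientation, and they change sign with it. We have $ne_1=e_1m=e_2$ and $ne_2=e_2m=-e_1$. A normal vector $\nu$ satisfies $\nu\bar e_i=-e_i\bar\nu$ and $\bar\nu e_i=-\bar e_i\nu$, so $\nu m=-n\nu$. Hence for every $w\in\mathbb H$,

$$wm-nw=2w^\perp m,\qquad wm+nw\ \text{ is tangent}. \tag{3}$$

In conformal coordinates $X_y=X_xm$. Differentiating gives $0=X_{xx}+X_{yy}=X_x(m_xm+m_y)$. Replacing $X$ by $\bar X$ replaces $(n,m)$ by $(-m,-n)$. Therefore

$$m_2=-m_1m=mm_1,\qquad n_2=-nn_1. \tag{4}$$

The orthogonal complex structures on $\mathbb H$ are the left and right multiplications by unit imaginary quaternions. Suppose $n$ or $m$ is constant on an open set. By analyticity it is constant on a component of the orientation double cover. It is odd under the deck transformation, so $\Sigma$ is orientable and $X$ is holomorphic.

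Consequently, **if $X$ is not holomorphic, then $\Sigma$ contains a nondegenerate disc.** By this we mean a closed coordinate disc $\Delta$, with a chosen orthonormal frame, on which $X$ is injective and $n_1,m_1$ vanish nowhere. We write $U$ for the concentric open disc of half the radius.

### The Dirac operators

For $\mathbb H$-valued functions define
$$D\lambda=\bar e_1\lambda_1+\bar e_2\lambda_2=\bar e_2(\lambda_2+n\lambda_1),\qquad D'\psi=e_1\psi_1+e_2\psi_2=e_1(\psi_1+m\psi_2).$$
These operators do not depend on the frame or on its orientation, so they are globally defined. Replacing $X$ by $\bar X$ interchanges them. They are elliptic with real-analytic coefficients, so solutions of $D\lambda=0$ are real-analytic.

Since $\langle D\lambda,\psi\rangle+\langle\lambda,D'\psi\rangle=\operatorname{div}(\lambda\bar\psi)$, the formal adjoint of $D'$ is $-D$. On oriented open sets, (4) gives

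$$D'm=0,\qquad |D(n\lambda)|=|D\lambda|. \tag{5}$$

### The second variation

For $V\in C_c^\infty(\Sigma,\mathbb H)$, the second derivative of the area of $X+\tau V$ at $\tau=0$ is $Q(V)=\int q(dV,dV)$, where
$$q(F,F)=|F_1^\perp|^2+|F_2^\perp|^2+2\langle F_1,e_1\rangle\langle F_2,e_2\rangle-2\langle F_1,e_2\rangle\langle F_2,e_1\rangle .$$
As $X$ is minimal, $Q(V)=Q(V^\perp)$. Stability therefore means that $Q(V)\ge0$ for all such $V$, normal or not. We also write $q$ and $Q$ for the associated symmetric bilinear forms.

We claim that

$$q(F,G)=\langle(F_2+nF_1)^\perp,G_2+nG_1\rangle+\langle F_1m,G_2\rangle-\langle F_2m,G_1\rangle. \tag{6}$$

The right side is symmetric, so it suffices to take $G=F$. The first term is then $|F_2^\perp-F_1^\perp m|^2$. The other two add up to $2\langle F_1^\perp m,F_2^\perp\rangle$ plus the tangential terms of $q(F,F)$. This proves (6).

For $\mu\in\mathbb H$, formulas (3) and (6) give

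$$q(\mu\,dX,G)=\sum_i\langle\mu e_i,G_i\rangle. \tag{7}$$

## 3. The identity and the estimate

From now on, $Y$ denotes either the constant $1$ or the map $X-a$ for some $a\in\mathbb H$.

**Lemma 1.** *For every minimal immersion $X$ and every $\lambda\in C_c^\infty(\Sigma,\mathbb H)$,*
$$\sum_\varepsilon Q(\lambda\varepsilon Y)=2\int|Y|^2|D\lambda|^2 .$$

*Proof.* Write $d(\lambda\varepsilon Y)=F+G$, where $F=d\lambda\,\varepsilon Y$ and $G=\lambda\varepsilon\,dY$. By (1) and (2),
$$\sum_\varepsilon q(F,F)=2|Y|^2\Big(|\lambda_1|^2+|\lambda_2|^2+\langle\bar e_1\lambda_1,\bar e_2\lambda_2\rangle-\langle\bar e_2\lambda_1,\bar e_1\lambda_2\rangle\Big).$$
Since $e_1\bar e_2=-e_2\bar e_1$, the two inner products are negatives of each other. The sum is therefore $2|Y|^2|D\lambda|^2$.

If $Y=1$, then $G=0$ and we are done. If $Y=X-a$, then (7) and (1) give
$$\sum_\varepsilon\big(2q(F,G)+q(G,G)\big)=8\sum_i\langle\lambda_i,\lambda\rangle\langle Y,e_i\rangle+8|\lambda|^2=4\operatorname{div}(|\lambda|^2Y).$$
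This integrates to zero. ∎

**Lemma 2.** *Let $X$ be stable and let $\Delta$ be a nondegenerate disc. Suppose $Y$ has no zero on $\overline U$, and let $\eta\in C_c^\infty(U,\mathbb H)$. There is a constant $C$ such that, for all $\lambda,\psi\in C_c^\infty(\Sigma,\mathbb H)$,*

$$\Big|\int_U\langle\lambda_1,\eta\rangle\Big|\le C\,\big\||Y|D\lambda\big\|_{L^2(\Sigma)},\qquad \Big|\int_U\langle\psi_1,\eta\rangle\Big|\le C\,\big\||Y|D'\psi\big\|_{L^2(\Sigma)}. \tag{8}$$

*The constant depends only on $\eta$ and on the restrictions to $\overline U$ of $X$, $Y$ and the frame. It stays bounded under small smooth perturbations of these data.*

*Proof.* Keep the notation $F,G$ from Lemma 1, and put
$$E=F_2+nF_1=e_2(D\lambda)\varepsilon Y .$$
Thus $|E|=|Y||D\lambda|$. For $t\in C_c^\infty(U,\mathbb H)$, formulas (6) and (7) give
$$Q(\lambda\varepsilon Y,t)=\int\Big(\langle E^\perp,t_2+nt_1\rangle+\langle F_1m,t_2\rangle-\langle F_2m,t_1\rangle+\sum_i\langle\lambda\varepsilon Y_i,t_i\rangle\Big).$$

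Apply Stokes' theorem to the 1-form $\langle Fm,t\rangle$. The two middle terms then have the same integral as $\langle d(Fm)(e_1,e_2),t\rangle$. Since $Y_1m=Y_2$ and $Y_2m=-Y_1$,
$$\begin{aligned}d(Fm)(e_1,e_2)&=(\lambda_2\varepsilon Y_1-\lambda_1\varepsilon Y_2)m+F_2m_1-F_1m_2\\&=\sum_i\lambda_i\varepsilon Y_i+F_2m_1-F_1m_2 .\end{aligned}$$
Because $Y$ is harmonic, the last term of $Q(\lambda\varepsilon Y,t)$ integrates to $-\int\langle\sum_i\lambda_i\varepsilon Y_i,t\rangle$. This cancels the contribution of the sum above. By (4) and (3),
$$F_2m_1-F_1m_2=Em_1-nF_1m_1+F_1m_1m=Em_1+2(F_1m_1)^\perp m .$$
We have shown that

$$Q(\lambda\varepsilon Y,t)=\int\Big(2\langle(\lambda_1\varepsilon Ym_1)^\perp m,t\rangle+\langle E^\perp,t_2+nt_1\rangle+\langle Em_1,t\rangle\Big). \tag{9}$$

Now choose
$$t=t^\varepsilon=\frac{(\eta\varepsilon Ym_1)^\perp m}{4|Ym_1|^2}$$
and sum (9) over $\varepsilon$. By (2), the first terms on the right add up to $\int\langle\lambda_1,\eta\rangle$. The terms containing $E$ are bounded by a constant times $\||Y|D\lambda\|_{L^2}$.

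It remains to bound the left side. Since $Q\ge0$, the Cauchy–Schwarz inequality and Lemma 1 give
$$\Big|\sum_\varepsilon Q(\lambda\varepsilon Y,t^\varepsilon)\Big|\le\Big(2\sum_\varepsilon Q(t^\varepsilon)\Big)^{1/2}\big\||Y|D\lambda\big\|_{L^2}.$$
This proves the first inequality, with the stated dependence of the constant. The second inequality is the first one for the stable immersion $\bar X$. ∎

By approximation, (8) also holds for compactly supported Lipschitz functions.

**Lemma 3.** *Under the hypotheses of Lemma 2, there is a smooth $\lambda:\Sigma\to\mathbb H$ with $\int|\lambda|^2|Y|^{-2}\le C^2$ and*

$$\int\langle\lambda,D'\psi\rangle=\int_U\langle\psi_1,\eta\rangle\qquad\text{for all }\psi\in C_c^\infty(\Sigma,\mathbb H). \tag{10}$$

*It vanishes at every zero of $Y$.*

*Proof.* By (8), the rule $|Y|D'\psi\mapsto\int\langle\psi_1,\eta\rangle$ defines a linear functional of norm at most $C$ on a subspace of $L^2(\Sigma,\mathbb H)$. Represent it by $h\in L^2$ with $\|h\|_{L^2}\le C$, and put $\lambda=|Y|h$.

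Then (10) holds. It says that the distribution $D\lambda$ is a smooth function, so $\lambda$ is smooth. If $Y(o)=0$, then $|Y|\le\operatorname{dist}(\cdot,o)$, so $|Y|^{-2}$ is not integrable near $o$. Hence $\lambda(o)=0$. ∎

**Lemma 4.** *Let $\Delta$ be a nondegenerate disc, and let $\eta=\varphi m_1$, where $\varphi\in C_c^\infty(U)$ is nonnegative and not identically zero. Suppose $\lambda$ is smooth on $\operatorname{int}\Delta$ and satisfies (10) for all $\psi$ supported there. Then $\lambda$ does not vanish identically on $\operatorname{int}\Delta\setminus\overline U$.*

*Proof.* Take $\psi=\chi m$, where $\chi\in C_c^\infty(\operatorname{int}\Delta)$ equals $1$ near $\overline U$. By (5), $D'\psi=0$ near $\overline U$. If $\lambda$ vanished outside $\overline U$, the left side of (10) would be zero. The right side is $\int\varphi|m_1|^2>0$. ∎

## 4. Proofs of Theorems A and B

### Proof of Theorem A

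Suppose $X$ is not holomorphic. Choose a nondegenerate disc $\Delta$, and choose $\eta$ as in Lemma 4. Let $\lambda\in L^2$ be the solution of (10) given by Lemma 3 for the weight $1$.

Fix $o\in\operatorname{int}\Delta\setminus\overline U$ and put $Y=X-X(o)$. This has no zero on $\overline U$, because $X|_\Delta$ is injective. Let $\lambda^o$ be the solution of (10) given by Lemma 3 for this $Y$. The difference $\mu=\lambda-\lambda^o$ satisfies

$$D\mu=0,\qquad \int\frac{|\mu|^2}{1+|Y|^2}<\infty,\qquad \mu(o)=\lambda(o). \tag{11}$$

*Step 1: $\mu$ is constant.* Let $r$ be the intrinsic distance from $o$, so that $|Y|\le r$. For $R\ge1$, let $\chi_R$ equal $1$ for $r\le R$, equal $2-r/R$ for $R\le r\le2R$, and vanish elsewhere. By completeness it has compact support. Since $|d\chi_R|^2\le5/(1+|Y|^2)$,
$$\int|D(\chi_R\mu)|^2=\int|d\chi_R|^2|\mu|^2\le5\int_{r\ge R}\frac{|\mu|^2}{1+|Y|^2}\longrightarrow0 .$$
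Apply the first inequality in (8) to $\chi_R\mu$, with weight $1$ and an arbitrary test function in place of $\eta$. Letting $R\to\infty$ gives $\mu_1=0$ on $U$. Then also $\mu_2=-n\mu_1=0$ on $U$. By analyticity, $\mu$ is constant on $\Sigma$.

*Step 2: $\mu=0$.* We have
$$\operatorname{div}\frac{Y}{1+|Y|^2}=\frac{2+2|Y^\perp|^2}{(1+|Y|^2)^2}.$$
Multiply by $\chi_R$, integrate by parts, and use $|d\chi_R||Y|\le2$. This gives
$$\int_{r\le R}\frac1{(1+|Y|^2)^2}\le\int_{r\ge R}\frac1{1+|Y|^2}.$$
The left side is positive and increases with $R$, so the right side does not tend to zero. Hence $\int(1+|Y|^2)^{-1}=\infty$. By (11), the constant $\mu$ is zero.

It follows that $\lambda(o)=0$. The function $\lambda$ does not depend on $o$, so it vanishes on all of $\operatorname{int}\Delta\setminus\overline U$. This contradicts Lemma 4. ∎

### Proof of Theorem B

The limit $X$ is minimal. Suppose it is not holomorphic. Let $r$ be the distance in $\Sigma^k$ from the centre of $\Delta$, and choose $r_0\ge1$ with $r\le r_0$ on $\Delta$ for all $k$. Now shrink $\Delta$ to a nondegenerate disc for $X$. Choose $\eta$ for $X$ as in Lemma 4, and choose frames for $X^k$ that converge smoothly on $\Delta$. For large $k$, Lemmas 2 and 3 apply to $X^k$ with constants independent of $k$.

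Let $\lambda^k$ be the solutions for the weight $1$. They are bounded in $L^2$. By interior elliptic estimates, a subsequence converges locally smoothly on $\operatorname{int}\Delta$ to a solution $\lambda$ of (10) for $X$.

Fix $o\in\operatorname{int}\Delta\setminus\overline U$. Subtract from $\lambda^k$ the solution for $Y=X^k-X^k(o)$. The difference $\mu^k$ satisfies
$$D\mu^k=0,\qquad\int_{\Sigma^k}\frac{|\mu^k|^2}{1+r^2}\le C,\qquad\mu^k(o)=\lambda^k(o).$$
A further subsequence converges locally smoothly on $\operatorname{int}\Delta$ to some $\mu$ with $D\mu=0$ and $\mu(o)=\lambda(o)$.

Let $\chi^k$ equal $1$ for $r\le r_0$, vanish for $r\ge R_k$, and be affine in $\log r$ in between. Then
$$\|D(\chi^k\mu^k)\|_{L^2}\le \frac{C'}{\log(R_k/r_0)}\longrightarrow0 .$$
Since $\Sigma^k$ is oriented, its Gauss map $n^k$ is globally defined. By (5), the same bound holds for $\chi^kn^k\mu^k$.

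Inequality (8) now gives $\mu_1=0$ and $(n\mu)_1=0$ on $U$. As $n_1\ne0$, we get $\mu=0$ on $U$, and hence on $\operatorname{int}\Delta$ by analyticity. So $\lambda(o)=0$ for every $o\in\operatorname{int}\Delta\setminus\overline U$, contradicting Lemma 4. ∎

## 5. Area-minimizing currents

We use three known results.

* **Interior structure** [Ch, DSS]. A two-dimensional area-minimizing integral current has a discrete interior singular set. Near each singular point it is a finite sum, with positive integer multiplicities, of branched minimal discs that meet only at that point.
* **Allard's theorems** [Al]. Suppose minimizing currents converge together with their masses, and their boundaries are smooth and converge smoothly. Then the convergence is smooth near every multiplicity-one regular point of the limit. This includes boundary points where the limit is a smooth multiplicity-one surface with boundary.
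* **Morgan's theorem** [Mo]. If a sum of oriented 2-planes through the origin is area-minimizing, without cancellation, then they are all complex lines, with their complex orientations, for one orthogonal complex structure on their span.

To apply Theorem B we remove branch points by perturbing the boundary. The next lemma is a version of the index theorems of Böhme–Tromba and Tomi–Tromba [BT, TT]. We give a proof because we need arbitrary genus and several boundary curves.

**Lemma 5.** *Let $\Gamma$ be a closed 1-manifold. Consider branched minimal immersions into $\mathbb R^4$ of compact oriented surfaces with boundary $\Gamma$ that are smooth immersions near the boundary and have at least one interior branch point. Their boundary values form a meagre subset of $C^\infty(\Gamma,\mathbb R^4)$.*

*Proof.* Near a branch point, in a suitable conformal coordinate $\zeta$,

$$X=a+L(\zeta^d)+O(|\zeta|^{d+1}), \tag{12}$$

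where $d\ge2$ and $L:\mathbb C\to\mathbb R^4$ is a linear isometry. Up to reparametrization, there are countably many choices of the surface $M$, the branch points $p_1,\dots,p_k$, the coordinates near them, and the multiplicities $d_j$. Fix one choice. Every component of $M$ has boundary, since there are no closed minimal surfaces in $\mathbb R^4$.

*Step 1: function spaces.* Let $\rho$ be a positive smooth function on $M^\circ=M\setminus\{p_1,\dots,p_k\}$ that equals $|\zeta|^{d_j}$ near $p_j$. Give $M^\circ$ cylindrical ends with coordinates
$$(s,\vartheta)=(\log\rho,\ d_j\arg\zeta)\in\mathbb R\times(\mathbb R/2\pi d_j\mathbb Z).$$
Fix $\delta$ with $1<\delta<1+1/\max d_j$, and put $C^{l,\alpha}_\delta=\rho^\delta C^{l,\alpha}$.

Let $\mathcal S$ be the set of minimal immersions of $M^\circ$ that satisfy (12), with all cylindrical derivatives, at each $p_j$. Metrize $\mathcal S$ by the data $(a_j,L_j)$ and the $C^4_\delta$ norm of what remains after the cut-off leading terms are subtracted. These remainders lie in the closure of the compactly supported smooth maps, so $\mathcal S$ is separable. It therefore suffices to show that each $X\in\mathcal S$ has a neighbourhood whose boundary values are nowhere dense.

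*Step 2: nearby surfaces.* Let a small $b\in\mathbb R^{8k}$ specify, for each $p_j$, a translation and a tilt of the tangent plane (four parameters each). Choose rigid motions $\Phi_b(x)$, smooth in $(b,x)$, that are independent of $x$ near each $p_j$ and realize these data there. Take them to be the identity near $\Gamma$ and for $b=0$. Extend boundary data $\beta\in C^{2,\alpha}(\Gamma,\mathbb R^4)$ to $\tilde\beta$ by a fixed cutoff in a collar. For normal fields $u\in C^{2,\alpha}_\delta$ with $u|_\Gamma=0$, set
$$X_{b,\beta,u}(x)=\Phi_b(x)\big(X(x)+u(x)\big)+\tilde\beta(x).$$

Every $X'\in\mathcal S$ near $X$ is a reparametrization of such a map, with $\beta=(X'-X)|_\Gamma$ and $(b,\beta,u)$ small. Indeed, choose $b$ to match the branch points and their tangent planes, and rotate the coordinates $\zeta$ to match the maps $L_j$. The remaining difference is small in $C^4_\delta$ and vanishes on $\Gamma$. Its tangential part is removed by the pointwise implicit function theorem, uniformly on the ends because $\delta>1$.

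Take the mean curvature vector of $X_{b,\beta,u}$, rotate it back by $\Phi_b^{-1}$, and project it to the normal bundle of $X$. This defines a smooth map $\mathcal H(b,\beta,u)$ with values in $C^{0,\alpha}_{\delta-2}$. Its $u$-derivative at the origin is the Jacobi operator $\mathcal J$ with Dirichlet condition.

*Step 3: the index.* On the $j$-th end, $\rho^2\mathcal J$ converges exponentially to $\partial_s^2+\partial_\vartheta^2$ acting on $\mathbb R^2$-valued functions. The indicial roots are $l/d_j$ for $l\in\mathbb Z$, each of multiplicity $4$.

We use the Fredholm theory on cylindrical ends [LM, MP]. The operator is Fredholm when the weight is not an indicial root. Its index drops by the multiplicity when the weight increases across a root. Its cokernel is the kernel of the adjoint at the opposite weight.

By self-adjointness, the indices at small weights of opposite sign are negatives of each other. They differ by $4k$, so the index at a small positive weight is $-2k$. To reach $\delta$ we cross $d_j$ further roots on the $j$-th end. Hence
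$$\operatorname{ind}\mathcal J=-\sum_j(4d_j+2).$$

*Step 4: conclusion.* The cokernel consists of Jacobi fields $w$ that vanish on $\Gamma$. The $\beta$-derivative of $\mathcal H$ is $\mathcal J(\tilde\beta^\perp)$. Its pairing with $w$ is $-\int_\Gamma\langle\beta,\nabla^\perp_\nu w\rangle$, where $\nu$ is the outward conormal. If this vanishes for all smooth $\beta$, then $w$ has zero Cauchy data, and $w=0$ by unique continuation.

There is therefore a finite-dimensional space $Z\subset C^\infty(\Gamma,\mathbb R^4)$ such that the derivative of $\mathcal H$ in the variables $(b,\beta,u)$, with $\beta\in Z$, is onto. Its kernel $K$ has dimension
$$\dim Z+8k-\sum_j(4d_j+2)=\dim Z-\sum_j(4d_j-6)<\dim Z .$$

Let $Z'$ be a closed complement of $Z$ in $C^{2,\alpha}(\Gamma,\mathbb R^4)$. By the implicit function theorem, every sufficiently small zero of $\mathcal H$ has $\beta=\beta'+z(\beta',\kappa)$. Here $z$ is a smooth $Z$-valued map, and $\beta'$ and $\kappa$ range over small closed balls in $Z'$ and $K$. The set of all $\beta$ of this form is closed, because $K$ is finite-dimensional. It meets each translate of $Z$ in a set of measure zero, because $\dim K<\dim Z$. Its intersection with $C^\infty$ is therefore nowhere dense in $C^\infty$. ∎

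### Proof of Theorem C, part 1

By the interior structure theorem, $T=\sum\theta_iS_i$ with additive masses. Each $S_i$ is the multiplicity-one current of a proper branched minimal immersion of a connected Riemann surface, injective off a discrete set. Each $S_i$ is itself area-minimizing. Fix one of them, $S$, with parametrization $X$. Fix a small closed disc $\Delta$ that $X$ embeds in the regular part of $S$.

Choose a large $R$ such that $X(\Delta)\subset B_{R/2}$, and such that $\partial B_R$ avoids the singular set and is transverse to $S$. Let $S_R$ be the restriction of $S$ to $B_R$, and let $\Gamma$ be its smooth boundary.

We claim that $S_R$ is the only minimizer with boundary $\Gamma$. If $S'$ is any such minimizer, then $\tilde S=S'+(S-S_R)$ is an entire minimizer that agrees with $S$ outside $\overline{B_R}$. The set $\operatorname{reg}S\setminus\operatorname{sing}\tilde S$ is connected and unbounded. By analytic continuation, $\tilde S$ agrees with $S$ near every point of this set. Equality of masses then gives $\tilde S=S$.

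By Lemma 5 and Baire's theorem, there are embedded curves $\Gamma_j\to\Gamma$, converging smoothly, that bound no branched surface of the kind in that lemma. Let $S^j$ be a minimizer with boundary $\Gamma_j$. By compactness and the uniqueness just proved, $S^j\to S_R$ with convergence of masses. By Allard's theorems, the convergence is smooth and of multiplicity one near $\Gamma$ and near $X(\Delta)$.

In particular, for large $j$ the current $S^j$ has finitely many singular points. It is parametrized by a compact oriented branched minimal surface that is immersed near its boundary. Every component has boundary, and so has multiplicity one. By the choice of $\Gamma_j$ there are no branch points. The parametrization is thus an immersion, and it is stable because $S^j$ minimizes mass.

These stable immersed surfaces contain discs converging smoothly to $X|_\Delta$, at intrinsic distance at least $R/2-1$ from the boundary. Let $R\to\infty$ and take a diagonal sequence. Theorem B, applied to the interiors of the components containing these discs, shows that $X|_\Delta$ is holomorphic. By analyticity $X$ is holomorphic everywhere. Since $X$ is proper, its image is a closed irreducible complex curve. ∎

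### Proof of Theorem C, part 2

Let $C$ and $C'$ be two distinct components. Their sum is area-minimizing. One of them, say $C'$, has a parabolic normalization $X'$.

Fix $v\in\mathbb R^4$ and a ball $B$. By parabolicity, there are compactly supported functions $\chi$ of arbitrarily small Dirichlet energy with $\chi=1$ on $(X'+v)^{-1}(B)$. Area is at most energy, and $X'$ is conformal and harmonic. So replacing $X'$ by $X'+\chi v$ increases area by at most $\frac12|v|^2\int|d\chi|^2$.

It follows that the parts of $C$ and $C'+v$ in $B$ cannot be replaced by a current with the same boundary and with mass less than the sum of their areas. Otherwise the two modifications together would decrease the mass of $[C]+[C']$.

Given regular points $x\in C$ and $x'\in C'$, take $v=x-x'$ and blow up at $x$. By Morgan's theorem, the two oriented tangent planes are complex for a common orthogonal complex structure. In terms of the Gauss maps,
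$$n(x)=n'(x')\quad\text{or}\quad m(x)=m'(x').$$
The product of the two regular parts is connected, so by analyticity one of these equalities holds identically. Thus any two components share a constant value of $n$ or a constant value of $m$.

If all pairs share $n$, we are done. Otherwise some pair $C,C'$ does not share $n$, and hence shares $m$. No third component can share $n$ with both of them, so it shares $m$ with one of them. Then all components have the same constant $m$. ∎

## 6. Proof of Theorem D

We find a holomorphic disc whose second variation has a spectral gap. We then perturb it using a quadratic relation among its differentials, as in [AM].

Let $M$ be the compact genus-four curve $w^2=P(z)$, where $P$ has degree ten and simple roots. The holomorphic forms $\phi_j=z^j\,dz/w$, for $0\le j\le3$, have no common zero. Lift them to the universal cover, which is the upper half-plane with coordinate $\zeta=x+iy$. Then
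$$f=\int(\phi_0,\phi_1,\phi_2,\phi_3)$$
is a holomorphic immersion into $\mathbb C^4$. Its induced metric descends to $M$, so it is uniformly comparable to the hyperbolic metric.

**The normal bundle.** The tangent line of $f$ is spanned by $(1,z,z^2,z^3)$. The map $(v_j)\mapsto(zv_j-v_{j+1})_{j=0,1,2}$ gives an exact sequence on $\mathbb P^1$:
$$0\to\mathcal O(-3)\to\mathcal O^{\oplus4}\to\mathcal O(1)^{\oplus3}\to0 .$$
So the normal bundle of $f$ is the lift of $L^{\oplus3}$, where $L=z^*\mathcal O(1)$ satisfies $L^3\cong K_M$. The hyperbolic metric induces a metric on $L$ in which the frame $d\zeta^{1/3}$ has squared norm proportional to $y^{2/3}$. All Hermitian metrics on a bundle over the compact curve $M$ are comparable.

**The spectral gap.** The second variation of a holomorphic curve is a positive constant times $\int|\bar\partial s|^2$, for normal fields $s$ [Si]. To prove $Q(s)\ge c\int|s|^2$ for some $c>0$, it therefore suffices to show that

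$$4\int|u_{\bar\zeta}|^2y^{2/3}\,dx\,dy\ge\frac1{36}\int|u|^2y^{2/3-2}\,dx\,dy\qquad(u\in C_c^\infty). \tag{13}$$

Put $v=y^{1/3}u$ and $I=\int|v|^2y^{-2}\,dx\,dy$. For real $B$, let
$$\mathcal E(B)=\int|v_x+iv_y-iBv/y|^2\,dx\,dy .$$
The left side of (13) is $\mathcal E(1/3)$, and $\mathcal E(B)-B^2I$ is an affine function of $B$. At $B=0$ this function equals $\int|\nabla v|^2\,dx\,dy$, which is at least $I/4$ by Hardy's inequality. At $B=1/2$ it is at least $-I/4$. Interpolating gives $\mathcal E(1/3)-I/9\ge-I/12$, which is (13).

The second fundamental form of $f$ is bounded. Hence there is $c'>0$ such that

$$Q(s)\ge c'\int\big(|ds|^2+|s|^2\big) \tag{14}$$

for all compactly supported normal fields $s$, regarded as $\mathbb C^4$-valued functions.

**The perturbation.** Let $h$ be a bounded nonconstant holomorphic function on the half-plane. For real $\tau$, put
$$\psi=(h\phi_1,-h\phi_0,0,0),\qquad X_\tau=f+\tau\,\overline{\textstyle\int\psi}.$$
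The map $X_\tau$ is harmonic. It is conformal because $\sum_j\phi_j\psi_j=0$.

The form $\psi$ and its covariant derivative are bounded in the hyperbolic metric. So for small $\tau$, $X_\tau$ is a complete minimal immersion whose metric and normal projection differ from those of $f$ by $O(\tau)$, uniformly in $C^1$.

Let $s$ be a compactly supported normal field along $X_\tau$, and let $s_0$ be its projection to the normal bundle of $f$. Then
$$\|s-s_0\|_{H^1}\le C|\tau|\,\|s\|_{H^1},\qquad |Q_{X_\tau}(s)-Q_f(s_0)|\le C|\tau|\,\|s\|_{H^1}^2 .$$
By (14), $X_\tau$ is stable for small $\tau$.

Suppose $X_\tau$ were holomorphic for an orthogonal complex structure on an affine subspace. Then all the vectors $\partial X_\tau/\partial\zeta$ would lie in one isotropic subspace of $\mathbb R^8\otimes\mathbb C$. But, identifying each form with its coefficient of $d\zeta$, the complex bilinear product of these vectors at two points $\zeta,\zeta'$ is
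$$\frac\tau2\big(h(\zeta')-h(\zeta)\big)\big(\phi_0(\zeta)\phi_1(\zeta')-\phi_1(\zeta)\phi_0(\zeta')\big).$$
For $\tau\ne0$ this does not vanish identically. ∎
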